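\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dif}{\,\mathrm{d}}

\title[Cubes with random side lengths]{Weak type $(1,1)$ estimates for Hardy--Littlewood averaging operators over cubes with random side lengths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The weak type $(1,1)$ constant of the centered maximal function over cubes in $\RR^d$ is known to lie between $cd^{1/4}$ and $Cd\log d$. We find the exponent of growth when the sides of the cube are multiplied by independent Gamma distributed factors: the best constant in the averaged inequality is $\sqrt d$, up to a factor $(\log d)^{5/2}$. We also show that random perturbations of the sides of relative size $d^{-1+\varepsilon}$ already improve the Stein--Str\"omberg bound by a power of $d$. The exponent for the unperturbed cube remains open.
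\end{abstract}

\maketitle

\section{Introduction and notation}

For $p>1$ the behavior of the Hardy--Littlewood maximal function over cubes in high dimensions is now understood. Bourgain \cite{B} proved dimension-free bounds on $L^p(\RR^d)$. Bourgain, Mirek, Stein and Wr\'obel \cite{BMSW} began the study of the discrete analogue and obtained dimension-free bounds on $\ell^p(\ZZ^d)$ for $p>3/2$. Mirek, Szarek and Wr\'obel \cite{MSW} recently reached all $p>1$. For discrete Euclidean balls see \cite{HNW,JS}.

Much less is known at $p=1$. Let $\mathbf C_d$ be the best constant in the weak type $(1,1)$ inequality for centered cubes. By \cite{KMPW} it is the same on $\RR^d$ and on $\ZZ^d$. Aldaz \cite{Al} proved that $\mathbf C_d\to\infty$, and Aubrun \cite{Au} gave the first rate. The best published bounds we know are
\begin{equation}\label{eq:known}
cd^{1/4}\le \mathbf C_d\le Cd\log d,\qquad d\ge2,
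\end{equation}
due to Iakovlev and Str\"omberg \cite{IS} and to Stein and Str\"omberg \cite{SS}, respectively. The upper bound holds for every symmetric convex body. Naor and Tao \cite{NT} extended it to a class of metric measure spaces, in which it is optimal.

For Euclidean balls, Spector and Stockdale \cite{SpSt} recently obtained the bound $C\sqrt d\log d$, and Wang, Yu, Zhang, Zhang and Zhao \cite{WYZ} obtained $C(1+\log\log(3+d))$. Both papers pass through the heat semigroup. No such comparison with a semigroup is known for cubes.

In this article we obtain upper bounds for cubes that improve \eqref{eq:known} by a power of $d$, at the price of averaging over the units of length on the coordinate axes.

For $\lambda\in(0,\infty)^d$ let $R_\lambda=\prod_{i=1}^d[-\lambda_i/2,\lambda_i/2]$. For $f\in L^1(\RR^d)$ and $t>0$ set
\[
M_t^\lambda f(x)=\frac1{|tR_\lambda|}\int_{tR_\lambda}f(x-y)\dif y,\qquad M_*^\lambda f=\sup_{t>0}M^\lambda_t|f|.
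\]
A diagonal change of variables turns $R_\lambda$ into a cube, so each $M_*^\lambda$ has weak type constant exactly $\mathbf C_d$. Given a probability measure $\PP$ on $(0,\infty)^d$, let $\mathbf C(\PP)$ be the least constant such that
\begin{equation}\label{eq:def}
\alpha\int\big|\{x\in\RR^d: M_*^\lambda f(x)>\alpha\}\big|\dif\PP(\lambda)\le \mathbf C(\PP)\,\|f\|_{L^1}
\end{equation}
for all $f\in L^1(\RR^d)$ and $\alpha>0$. Clearly $1\le\mathbf C(\PP)\le\mathbf C_d$. Equivalently, \eqref{eq:def} concerns the maximal function over cubes, applied to an arbitrary function whose variables have been rescaled at random.

\subsection{The sharp exponent}
Let $\mathbb G_d$ be the law under which $\lambda_1,\ldots,\lambda_d$ are independent with density
\[
p(\lambda)=\lambda e^{-\lambda},\qquad\lambda>0.
\]
If each axis is cut at the points of an independent Poisson process of intensity one, then $\mathbb G_d$ is the law of the sides of the cell containing the origin. Our main result is the following.

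\begin{theorem}\label{thm:upper}
There is an absolute constant $C>0$ such that for every $d\ge2$
\[
\mathbf C(\mathbb G_d)\le C\sqrt d\,(\log d)^{5/2}.
\]
\end{theorem}

The exponent $1/2$ cannot be lowered.

\begin{theorem}\label{thm:lower}
There is an absolute constant $c>0$ such that for every $d\ge2$
\[
\mathbf C(\mathbb G_d)\ge c\sqrt d\,(\log d)^{-5/2}.
\]
\end{theorem}

Since $\mathbf C(\mathbb G_d)\le\mathbf C_d$, Theorem \ref{thm:lower} also applies to the cube itself. Theorem \ref{thm:upper} extends at once to sides $\beta_i\lambda_i$, where $\beta$ is any positive random vector independent of $\lambda$: condition on $\beta$ and change variables.

\subsection{Small perturbations of the cube}
The boxes in Theorem \ref{thm:upper} are far from being cubes. A power saving survives under very small perturbations, as in the smoothed analysis of Spielman and Teng \cite{ST}. Let $\mathbb L_{d,\sigma}$ be the law under which $\log\lambda_1,\ldots,\log\lambda_d$ are independent centered Gaussian variables with variance $\sigma^2$.

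\begin{theorem}\label{thm:small}
There is an absolute constant $C>0$ such that for every $d\ge2$ and $0<\sigma\le1$
\[
\mathbf C(\mathbb L_{d,\sigma})\le C\big(d^{2/3}+\sqrt{d/\sigma}\big)\log d.
\]
\end{theorem}

Thus $\sigma=d^{-1/3}$ gives the bound $Cd^{2/3}\log d$. For $0<\varepsilon\le2/3$, the choice $\sigma=d^{-1+\varepsilon}$ gives $Cd^{1-\varepsilon/2}\log d$.

\subsection{What is not proved}
These theorems do not improve the upper bound for $\mathbf C_d$. In \eqref{eq:def} the function and the level are fixed before the box is chosen, and this order is essential.

The range of $\sigma$ in Theorem \ref{thm:small} stops just short of the deterministic problem. If $\sigma\le d^{-1}(\log d)^{-1/2}$, then with probability at least $1/2$ all the sides are $1+O(1/d)$. On this event $M_*^\lambda f$ is pointwise comparable to the maximal function over cubes, so $\mathbf C(\mathbb L_{d,\sigma})\simeq\mathbf C_d$. Whether $\mathbf C_d=d^{1/2+o(1)}$ remains open. Theorem \ref{thm:small} shows that an example with nearly linear growth would be destroyed by random changes of the sides of relative size $d^{-1+\varepsilon}$.

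\subsection{Overview of the methods}
In Section \ref{sec:2} we reduce both upper bounds to $O(\log d)$ dyadic scales. This is the localization principle of Naor and Tao \cite{NT}, arranged so that the decomposition of $f$ does not depend on $\lambda$. The same section contains the proof of Theorem \ref{thm:lower}. It uses a periodic product function, as do the examples in \cite{Al,Au,IS}.

The proof of Theorem \ref{thm:upper} rests on two one-dimensional facts, proved in Section \ref{sec:3}. Both concern averages truncated at the level under consideration.

The first fact reflects the martingale formed by averages over Poisson cells. It shows that the effect of resampling a single side, squared and summed over all sides and all scales, is at most $C\|f\|_{L^1}$.

The second fact converts this information into a bound for the derivative under dilation. Such a conversion is false for general functions. It is possible here because the mass of a box increases with each of its sides, and it costs a factor of about $\sqrt d$.

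Section \ref{sec:4} finishes the proof with a Rademacher--Menshov argument, as in \cite{BMSW}. The plan of proving $L^2$ estimates at a fixed level and adding them over dyadic resolutions in time also appears in \cite{SpSt}, where the estimates come from partial balayage.

Theorem \ref{thm:small} is proved in Section \ref{sec:5}. A pathwise form of Doob's argument, of the kind studied in \cite{ABP}, reduces it to a comparison between the faces of a box and its interior. We make this comparison by pushing out one face while keeping the opposite face fixed. For exact cubes this move is not available.

\subsection{Notation}
\begin{itemize}
\item Throughout, $d\ge2$. We write $A\lesssim B$ if $A\le CB$ with an absolute constant $C$, and $A\simeq B$ if $A\lesssim B\lesssim A$. We put $D=2d^4$ and $T=\log D$.
\item Given $\PP$, let $m$ be the product of Lebesgue measure on $\RR^d$ and $\PP$.
\item For $0\le f\in C_c^\infty(\RR^d)$ and $\tau\in\RR$ we write
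\[
u_\tau(x,\lambda)=M^\lambda_{e^\tau}f(x),\qquad \Lambda_i=\lambda_i\partial_{\lambda_i}.
\]
The function $u_\tau+\Lambda_iu_\tau$ is the average of $f$ over the two faces of $x+e^\tau R_\lambda$ orthogonal to the $i$-th axis. Hence
\begin{equation}\label{eq:basic}
\partial_\tau u_\tau=\sum_{i=1}^d\Lambda_iu_\tau,\qquad \Lambda_iu_\tau\ge-u_\tau,\qquad \int u_\tau\dif x=\|f\|_{L^1}.
\end{equation}
Moreover, $|\Lambda_iu_\tau|\le\|f\|_{L^\infty}$ and $\int|\Lambda_iu_\tau|\dif x\le2\|f\|_{L^1}$. These bounds justify the uses of Fubini's theorem and the integrations by parts below.
\item For $s\ge0$ let
\[
\Psi(s)=\frac s{1+s},\qquad \Phi(s)=\int_0^s\Psi=s-\log(1+s).
\]
Then $0\le\Phi(s)\le s$, $\Psi(s)^2\le s$ and $0\le s\Psi'(s)\le\Psi(s)\le1$. Since $0\le\Psi'\le1$, for all $a,b\ge0$ we also have
\begin{equation}\label{eq:breg}
\Phi(b)-\Phi(a)-\Psi(a)(b-a)\ge\int_a^b(\Psi(s)-\Psi(a))\Psi'(s)\dif s=\tfrac12(\Psi(b)-\Psi(a))^2.
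\end{equation}
\end{itemize}

\section{Localization and the proof of Theorem \ref{thm:lower}}\label{sec:2}

\subsection{A localization principle}
Let $\mathcal G=[d^{-3},d^3]^d$.

\begin{proposition}\label{prop:loc}
Suppose that for every $0\le f\in C_c^\infty(\RR^d)$
\begin{equation}\label{eq:loc}
m\Big\{\sup_{0\le\tau\le T}u_\tau>1\Big\}\le W\|f\|_{L^1}.
\end{equation}
Then $\mathbf C(\PP)\lesssim1+W+\PP(\mathcal G^c)\,d\log d$.
\end{proposition}

\begin{proof}
By approximation in $L^1$, Fatou's lemma and dilation, \eqref{eq:loc} gives
\begin{equation}\label{eq:loc2}
m\Big\{\sup_{D^k\le t\le D^{k+1}}M_t^\lambda f>1\Big\}\le W\|f\|_{L^1}
\end{equation}
for all $0\le f\in L^1(\RR^d)$ and $k\in\ZZ$. The boxes with $\lambda\notin\mathcal G$ are handled by the upper bound in \eqref{eq:known}. By homogeneity and monotone convergence, it remains to show that for each $K\in\ZZ$ the set
\[
\Omega=\Big\{(x,\lambda)\in\RR^d\times\mathcal G:\ \sup_{t\le D^{K+1}}M^\lambda_tf(x)>e+1\Big\}
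\]
satisfies $m(\Omega)\le2(1+3W)\|f\|_{L^1}$.

Choose $\omega$ uniformly in $[0,D^{K+2})^d$. Call the sets $\omega+D^j(n+[0,1)^d)$, $n\in\ZZ^d$, the cubes of generation $j$. These cubes are nested. The stopping cubes are the maximal ones on which the average of $f$ exceeds $1$. Let $E$ be their union, and let $b_j$ be the restriction of $f$ to the stopping cubes of generation $j$. These objects depend on $\omega$ but not on $\lambda$, and
\[
|E|\le\sum_j\|b_j\|_{L^1}\le\|f\|_{L^1}.
\]

Fix $(x,\lambda)\in\Omega$. Choose $k\le K$ and $t\in[D^k,D^{k+1}]$ with $M^\lambda_tf(x)>e+1$, and put $B=x+tR_\lambda$. The box $B$ lies in a single cube of generation $k+2$ with probability at least
\[
1-\sum_{i=1}^dt\lambda_iD^{-k-2}\ge1-d^4/D=1/2.
\]
Suppose that this happens and that $x\notin E$. Then $b_j=0$ on $B$ for all $j\ge k+2$.

The function $h=f-\sum_{j\ge k-1}b_j$ has average at most $1$ on every cube of generation $k-1$. Indeed, if such a cube lies in a stopping cube then $h$ vanishes on it, and otherwise the average of $f$ on it is at most $1$. The cubes of generation $k-1$ that meet $B$ lie in a box with sides
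\[
t\lambda_i+2D^{k-1}\le(1+1/d)t\lambda_i.
\]
Therefore $M_t^\lambda h(x)\le e$, and so $M_t^\lambda(b_{k-1}+b_k+b_{k+1})(x)>1$. By Fubini's theorem and \eqref{eq:loc2},
\[
\tfrac12m(\Omega)\le\EE_\omega\Big[|E|+W\sum_k\|b_{k-1}+b_k+b_{k+1}\|_{L^1}\Big]\le(1+3W)\|f\|_{L^1}.\qedhere
\]
\end{proof}

Under $\mathbb G_d$, and under $\mathbb L_{d,\sigma}$ with $\sigma\le1$, each $\lambda_i$ lies outside $[d^{-3},d^3]$ with probability $O(d^{-3})$. So in both cases Proposition \ref{prop:loc} gives $\mathbf C(\PP)\lesssim1+W$.

\subsection{Proof of Theorem \ref{thm:lower}}
We may assume that $d$ is large. For a large number $R$, chosen below, let
\[
f(x)=\prod_{i=1}^d\big(1+\tfrac12\cos(2Rx_i)\big).
\]
Then $M_t^\lambda f(x)=\prod_{i=1}^dg_t(x_i,\lambda_i)$, where for scalar $x$ and $\lambda$
\[
g_t(x,\lambda)=1+\frac{\sin(Rt\lambda)}{2Rt\lambda}\cos(2Rx).
\]
In this proof, probabilities and expectations refer to $x$ uniformly distributed on a period cell and to $\lambda$ independent with law $\mathbb G_d$.

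Apply \eqref{eq:def} to the restriction of $f$ to $[-L,L]^d$, divide by $(2L)^d$, and let $L\to\infty$. Fatou's lemma gives
\begin{equation}\label{eq:torus}
\operatorname{Prob}\Big(\sup_{1\le t\le2}M_t^\lambda f(x)>\alpha\Big)\le\mathbf C(\mathbb G_d)/\alpha.
\end{equation}

For $t\in[1,2]$ we have $\EE g_t=1$ and
\begin{equation}\label{eq:second}
\EE g_t^2\le1+\int_0^\infty\min\{1,(R\lambda)^{-2}\}p(\lambda)\dif\lambda\le1+CR^{-2}\log R.
\end{equation}
Let $s,t\in[1,2]$ with $|s-t|\ge16/R$. Expanding the square, we get for large $R$
\[
\int_1^2\Big(\frac{\sin(Rt\lambda)}t-\frac{\sin(Rs\lambda)}s\Big)^2\dif\lambda\ge\frac1{2t^2}+\frac1{2s^2}-\frac2{R|s-t|}-\frac CR\ge\frac1{10}.
\]
Hence $\EE(g_t-g_s)^2\gtrsim R^{-2}$. Since $1/2\le g_s,g_t\le3/2$, there is an absolute $c_0\in(0,1)$ such that
\begin{equation}\label{eq:aff}
\EE\sqrt{g_sg_t}=1-\tfrac12\EE(\sqrt{g_t}-\sqrt{g_s})^2\le1-c_0R^{-2}.
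\end{equation}

Take $R=(c_0d/\log d)^{1/2}$ and $N=\lfloor R/16\rfloor$. Put $F_j=M^\lambda_{1+16j/R}f$ for $1\le j\le N$, and $F=\max_jF_j$. By \eqref{eq:aff} and independence,
\[
\EE\min\{F_j,F_k\}\le\EE\sqrt{F_jF_k}\le1/d\qquad\text{for }j\ne k.
\]
Consequently
\[
\EE F\ge\sum_j\EE F_j-\sum_{j<k}\EE\min\{F_j,F_k\}\ge N-\frac{N^2}{2d}\ge\frac N2.
\]
On the other hand, \eqref{eq:second} gives $\EE F^2\le\sum_j\EE F_j^2\le A$, where $A=\exp(C\log^2d)$. By \eqref{eq:torus},
\[
\EE F\le1+\int_1^A\operatorname{Prob}(F>\alpha)\dif\alpha+\frac{\EE F^2}A\le2+\mathbf C(\mathbb G_d)\log A.
\]
It follows that $\mathbf C(\mathbb G_d)\gtrsim N/\log^2d\gtrsim\sqrt d\,(\log d)^{-5/2}$. \qed

\section{One-dimensional estimates}\label{sec:3}

In this section $\lambda$ is a scalar variable. The symbols $\EE$, $\Var$ and $\|\cdot\|$ denote the expectation, variance and $L^2$ norm with respect to $p(\lambda)\dif\lambda$. Put $\Lambda=\lambda\frac{\mathrm d}{\mathrm d\lambda}$. Since $(\lambda p)'=(2-\lambda)p$, we have
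\begin{equation}\label{eq:ibp}
\EE[\Lambda F]=\EE[(\lambda-2)F]
\end{equation}
whenever $F\in C^1(0,\infty)$ and both $F$ and $\Lambda F$ are bounded.

\subsection{Resampling a side}
For $0\le\rho\in L^1(\RR)$ let $\rho_I$ be the average of $\rho$ over an interval $I$. Write $I(x,\lambda)=[x-\lambda/2,x+\lambda/2]$.

\begin{lemma}\label{lem:cut}
For every $0\le\rho\in L^1(\RR)$,
\[
\int_\RR\Var\big[\Psi(\rho_{I(x,\lambda)})\big]\dif x\le8\int_\RR\EE\big[(2-\lambda)\Phi(\rho_{I(x,\lambda)})\big]\dif x.
\]
\end{lemma}

\begin{proof}
For $\ell,k>0$ define
\begin{align*}
h(\ell)&=\int_\RR\Phi(\rho_{[a,a+\ell]})\dif a\le\|\rho\|_{L^1},\\
N_+(\ell,k)&=\int_\RR\big(\Psi(\rho_{[a,a+\ell]})-\Psi(\rho_{[a,a+\ell+k]})\big)^2\dif a,\\
N_-(\ell,k)&=\int_\RR\big(\Psi(\rho_{[a,a+\ell]})-\Psi(\rho_{[a-k,a+\ell]})\big)^2\dif a.
\end{align*}
Cut an interval $I$ into a left part $I'$ of length $\ell$ and a right part $I''$ of length $k$. Then $\ell\rho_{I'}+k\rho_{I''}=(\ell+k)\rho_I$. Apply \eqref{eq:breg} to the pairs $(\rho_I,\rho_{I'})$ and $(\rho_I,\rho_{I''})$, and add the results with weights $\ell$ and $k$. The linear terms cancel. Integrating over the position of $I$, we obtain
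\[
\tfrac12\big(\ell N_+(\ell,k)+kN_-(k,\ell)\big)\le\ell h(\ell)+kh(k)-(\ell+k)h(\ell+k).
\]
Now integrate against $e^{-\ell-k}\dif\ell\dif k$. The right side becomes $\int_0^\infty(2\lambda-\lambda^2)e^{-\lambda}h(\lambda)\dif\lambda$. Thus
\begin{equation}\label{eq:S}
S:=\int_0^\infty\!\!\int_0^\infty\big(N_+(\ell,k)+N_-(\ell,k)\big)\,\ell e^{-\ell-k}\dif\ell\dif k\le2\EE[(2-\lambda)h].
\end{equation}

We can pass from $I(x,\lambda)$ to $I(x,\lambda+2k)$ by adding a segment of length $k$ on the right and then one on the left. Writing the variance as an integral over the pairs $\lambda<\lambda+2k$, we get
\begin{multline*}
\int_\RR\Var\big[\Psi(\rho_{I(x,\lambda)})\big]\dif x\\
\le4\int_0^\infty\!\!\int_0^\infty\big(N_+(\lambda,k)+N_-(\lambda+k,k)\big)p(\lambda)p(\lambda+2k)\dif\lambda\dif k.
\end{multline*}
Since $\lambda+2k\le2(\lambda+k)$ and $2ye^{-y}\le1$ for $y\ge0$,
\[
p(\lambda)p(\lambda+2k)\le\min\big\{\lambda e^{-\lambda-k},\ (\lambda+k)e^{-(\lambda+k)-k}\big\}.
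\]
Use the first bound for $N_+$ and the second, with $\ell=\lambda+k$, for $N_-$. The integral of the variance is then at most $4S$, and \eqref{eq:S} completes the proof.
\end{proof}

\subsection{Differentiating in a side}
The next estimate has no derivatives on its right side. It depends on the monotonicity of both functions.

\begin{lemma}\label{lem:mono}
Let $v,w\in C^1(0,\infty)$ be nonnegative, with $v,w,\Lambda v,\Lambda w$ bounded. Suppose that $\lambda v(\lambda)$ and $\lambda w(\lambda)$ are nondecreasing. Then for every $0<\eta\le1$
\[
|\EE[w\Lambda v]|\lesssim\mathcal B:=\eta^{-1}(\Var v+\Var w)+\eta\,\EE\big[(1+\lambda)^2(v^2+w^2)\big].
\]
\end{lemma}

\begin{proof}
Put $v_0=v-\EE v$, $w_0=w-\EE w$ and
\[
\widetilde w(\lambda)=\frac1\eta\int_0^\eta w(e^{-\theta}\lambda)\dif\theta,\qquad\text{so that}\qquad\Lambda\widetilde w(\lambda)=\frac{w(\lambda)-w(e^{-\eta}\lambda)}\eta.
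\]
A change of variables shows that $\EE[F(e^{-\theta}\lambda)]\le e^2\EE F$ for $F\ge0$ and $0\le\theta\le1$. Applying this to $w_0^2$ and to $(1+\lambda)^2w^2$ gives
\begin{equation}\label{eq:smooth}
\|\widetilde w-w\|+\eta\|\Lambda\widetilde w\|\lesssim\|w_0\|,\qquad\|(1+\lambda)\widetilde w\|\lesssim\|(1+\lambda)w\|.
\end{equation}

The monotonicity assumptions imply $w\ge e^{-\eta}\widetilde w$ and $\Lambda v+v\ge0$. Hence $\EE[(w-e^{-\eta}\widetilde w)(\Lambda v+v)]\ge0$, that is,
\begin{equation}\label{eq:one}
\EE[w\Lambda v]\ge e^{-\eta}\EE[\widetilde w\Lambda v]+\EE[(\widetilde w-w)v]-(1-e^{-\eta})\EE[\widetilde wv].
\end{equation}
By \eqref{eq:smooth}, the last two terms are $O(\|w_0\|\|v\|+\eta\|w\|\|v\|)$. For the first, \eqref{eq:ibp} and \eqref{eq:smooth} give
\[
|\EE[\widetilde w\Lambda v]|=\big|\EE\big[v_0\big((\lambda-2)\widetilde w-\Lambda\widetilde w\big)\big]\big|\lesssim\|v_0\|\|(1+\lambda)w\|+\eta^{-1}\|v_0\|\|w_0\|.
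\]
All these quantities are $O(\mathcal B)$, because $2ab\le a^2+b^2$ and $2ab\le\eta^{-1}a^2+\eta b^2$. Thus $\EE[w\Lambda v]\ge-C\mathcal B$. By symmetry, $\EE[v\Lambda w]\ge-C\mathcal B$.

Finally, by \eqref{eq:ibp} and $\EE(\lambda-2)=0$,
\[
\EE[w\Lambda v]+\EE[v\Lambda w]=\EE[(\lambda-2)v_0w]+\EE v\cdot\EE[(\lambda-2)w_0]=O(\mathcal B).
\]
This gives the matching upper bound $\EE[w\Lambda v]\le C\mathcal B$.
\end{proof}

\section{Maximal estimates: proof of Theorem \ref{thm:upper}}\label{sec:4}

Let $\PP=\mathbb G_d$ and $0\le f\in C_c^\infty(\RR^d)$. Set
\[
v_\tau=\Psi(u_\tau),\qquad\mathcal D(\tau)=\sum_{i=1}^d\int\Var_i(v_\tau)\dif m,
\]
where $\Var_i$ is the variance in $\lambda_i$ with all other variables fixed. Let $L=\lceil T\rceil+1$, so that $L\simeq\log d$.

\subsection{The total energy}
The function $H(\tau)=\int\Phi(u_\tau)\dif m$ takes values in $[0,\|f\|_{L^1}]$. It is Lipschitz, and by \eqref{eq:basic} and \eqref{eq:ibp}
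\[
-H'(\tau)=\sum_{i=1}^d\int(2-\lambda_i)\Phi(u_\tau)\dif m.
\]
Fix $i$, $\tau$ and all the variables $x_j,\lambda_j$ with $j\ne i$. Then $u_\tau$ is the average of a nonnegative integrable function on $\RR$ over the interval $I(x_i,e^\tau\lambda_i)$. Apply Lemma \ref{lem:cut} to a dilate of this function, integrate in the remaining variables, and sum over $i$. The result is $\mathcal D(\tau)\le-8H'(\tau)$. Hence
\begin{equation}\label{eq:energy}
\int_\RR\mathcal D(\tau)\dif\tau\le8\|f\|_{L^1}.
\end{equation}

\subsection{Increments}
We claim that for every $0<h\le1$
\begin{equation}\label{eq:inc}
\frac1h\int_0^L\|v_{\tau+h}-v_\tau\|_{L^2(m)}^2\dif\tau\lesssim\sqrt{dL}\,\|f\|_{L^1}.
\end{equation}
By \eqref{eq:basic},
\[
\Lambda_iv_\tau\ge-u_\tau\Psi'(u_\tau)\ge-v_\tau.
\]
So every $v_\tau$ satisfies the assumptions of Lemma \ref{lem:mono} in each variable $\lambda_i$. Also, $v_\tau^2\le u_\tau$ and $\EE(1+\lambda)^2=11$, which gives
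\[
\int(1+\lambda_i)^2v_\tau^2\dif m\le11\|f\|_{L^1}.
\]
Now write
\[
\|v_{\tau+h}-v_\tau\|_{L^2(m)}^2=\int_0^h\sum_{i=1}^d\int(v_{\tau+h}-v_\tau)\,\Lambda_iv_{\tau+s}\dif m\dif s.
\]
Apply Lemma \ref{lem:mono} in $\lambda_i$ with $v=v_{\tau+s}$, once for $w=v_{\tau+h}$ and once for $w=v_\tau$. We obtain
\[
\|v_{\tau+h}-v_\tau\|_{L^2(m)}^2\lesssim\int_0^h\Big(\frac{\mathcal D(\tau)+\mathcal D(\tau+s)+\mathcal D(\tau+h)}\eta+\eta d\|f\|_{L^1}\Big)\dif s.
\]
By \eqref{eq:energy}, the left side of \eqref{eq:inc} is therefore at most $C(\eta^{-1}+\eta dL)\|f\|_{L^1}$. The choice $\eta=(dL)^{-1/2}$ proves the claim.

\subsection{The dyadic decomposition}
Choose an integer $n$ with $d\le2^n<2d$, and fix $(x,\lambda)$. For an interval $J$ let $v_J$ be the average of $\tau\mapsto v_\tau$ over $J$.

Given $\tau\in[0,T]$, choose a dyadic interval $J_n\subseteq[\tau,\tau+2^{1-n}]\subseteq[0,L]$ of length $2^{-n}$. Since $\partial_\tau v_\tau\ge-d\,v_\tau$, we have $v_\tau\le e^2v_{J_n}$. Let $J_0\supseteq J_1\supseteq\dots\supseteq J_n$ be the dyadic intervals with $|J_k|=2^{-k}$. If $J'$ is the left half of $J_{k-1}$, then
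\[
|v_{J_k}-v_{J_{k-1}}|\le2^k\int_{J'}|v_{s+2^{-k}}-v_s|\dif s.
\]
Telescoping and using the Cauchy--Schwarz inequality, we find
\[
\sup_{0\le\tau\le T}v_\tau\lesssim\Big(\int_0^Lv_s^2\dif s\Big)^{1/2}+\sum_{k=1}^n\Big(2^k\int_0^L|v_{s+2^{-k}}-v_s|^2\dif s\Big)^{1/2}.
\]
Take norms in $L^2(m)$ and use \eqref{eq:inc}. This gives
\[
\Big\|\sup_{0\le\tau\le T}v_\tau\Big\|_{L^2(m)}^2\lesssim\big(L+n^2\sqrt{dL}\big)\|f\|_{L^1}\lesssim\sqrt d\,(\log d)^{5/2}\|f\|_{L^1}.
\]
Since $u_\tau>1$ exactly when $v_\tau>1/2$, Chebyshev's inequality yields \eqref{eq:loc} with $W\lesssim\sqrt d\,(\log d)^{5/2}$. Proposition \ref{prop:loc} completes the proof of Theorem \ref{thm:upper}. \qed

\section{Small perturbations: proof of Theorem \ref{thm:small}}\label{sec:5}

Let $\PP=\mathbb L_{d,\sigma}$ and $0\le f\in C_c^\infty(\RR^d)$. For $0\le\tau\le T$ put
\[
u_\tau^*=\max_{\tau\le s\le T}u_s,\qquad g_\tau=\Psi(u^*_\tau).
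\]

\subsection{A pathwise inequality}
Let $\Theta(s)=s\Psi(s)-\Phi(s)$. Then $\Theta(0)=0$ and $\Theta'(s)=s\Psi'(s)$, so $\Theta$ is increasing, and $\Theta(1)=\log2-1/2>0$.

Fix $(x,\lambda)$. The function $\tau\mapsto u_\tau^*$ is Lipschitz, and it is locally constant where $u_\tau^*>u_\tau$. So for almost every $\tau$
\[
\partial_\tau\big(u_\tau g_\tau-\Theta(u^*_\tau)\big)=g_\tau\partial_\tau u_\tau+(u_\tau-u^*_\tau)\Psi'(u^*_\tau)\partial_\tau u_\tau^*=g_\tau\partial_\tau u_\tau.
\]
At $\tau=T$ the differentiated expression equals $\Phi(u_T)\ge0$. Therefore
\[
\Theta(u_0^*)\le u_0+\int_0^Tg_\tau\partial_\tau u_\tau\dif\tau.
\]
Integrating with respect to $m$, we get
\begin{equation}\label{eq:doob}
m\{u_0^*>1\}\lesssim\|f\|_{L^1}+\int_0^T\!\!\int g_\tau\partial_\tau u_\tau\dif m\dif\tau.
\end{equation}

\subsection{Moving one face}
\begin{lemma}\label{lem:flux}
For every $0<\eta\le\sigma$ and $0\le\tau\le T$,
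\[
\int g_\tau\partial_\tau u_\tau\dif m\le\big(d\eta+e\sqrt{d/\eta}\big)\|f\|_{L^1}.
\]
\end{lemma}

\begin{proof}
Let $t=e^\tau$. Let $z$ be uniform on $[-1/2,1/2]^d$ and independent of $\lambda$, and let $\EE$ be the expectation in $(z,\lambda)$. Let $\EE^{(i)}$ be the same expectation, except that $z_i$ is uniform on $\{-1/2,1/2\}$. For $y\in\RR^d$ set
\[
G_y(z,\lambda)=g_\tau(x,\lambda),\qquad\text{where }x_j=y_j+t\lambda_jz_j\text{ for all }j.
\]
Then $0\le G_y\le1$. Since $u_\tau+\Lambda_iu_\tau$ is an average over two faces,
\begin{equation}\label{eq:palm}
\int g_\tau\partial_\tau u_\tau\dif m=\int_{\RR^d}f(y)\sum_{i=1}^d\big(\EE^{(i)}G_y-\EE G_y\big)\dif y.
\end{equation}

Fix $y$ and $i$, and suppose that $z_i=\pm1/2$. For $0\le\theta\le\eta$ define
\[
\lambda_i'=e^\theta\lambda_i,\qquad z_i'=\pm(e^{-\theta}-1/2),
\]
leaving the other coordinates unchanged. The corresponding centers satisfy $|x_i'-x_i|=t(\lambda_i'-\lambda_i)/2$. Hence
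\[
x+rR_\lambda\subseteq x'+rR_{\lambda'}\qquad\text{for every }r\ge t.
\]
The ratio of the volumes of these boxes is $e^\theta$, so $u_\tau^*(x,\lambda)\le e^\theta u^*_\tau(x',\lambda')$. Since $s\Psi'(s)\le1$, it follows that
\begin{equation}\label{eq:move}
G_y(z,\lambda)\le G_y(z',\lambda')+\eta.
\end{equation}

Now let $\theta$ be uniform on $[0,\eta]$ and independent of the other variables. For either sign, $z_i'$ lies in $[-1/2,1/2]$, determines $\theta$, and has density $e^\theta/\eta$ on its range. Given $\theta$, the variable $\log\lambda_i'$ is Gaussian with mean $\theta$ and variance $\sigma^2$. Its density with respect to the law of $\log\lambda_i$ has second moment $e^{\theta^2/\sigma^2}$.

Let $\omega$ be the density of the law of $(z_i',\lambda_i')$, averaged over the two signs, with respect to the law of $(z_i,\lambda_i)$ under $\EE$. Put $\omega_i=\omega(z_i,\lambda_i)$. By the preceding paragraph and convexity,
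\[
\EE\omega_i=1,\qquad\EE\omega_i^2\le\frac1{\eta^2}\int_0^\eta e^{\theta+\theta^2/\sigma^2}\dif\theta\le\frac{e^2}\eta.
\]
Averaging \eqref{eq:move} gives $\EE^{(i)}G_y\le\EE[\omega_iG_y]+\eta$. The variables $\omega_1,\ldots,\omega_d$ are independent, so by the Cauchy--Schwarz inequality
\[
\sum_{i=1}^d\big(\EE^{(i)}G_y-\EE G_y\big)\le d\eta+\EE\Big[G_y\sum_{i=1}^d(\omega_i-1)\Big]\le d\eta+e\sqrt{d/\eta}.
\]
Inserting this in \eqref{eq:palm} proves the lemma.
\end{proof}

Take $\eta=\min\{\sigma,d^{-1/3}\}$ in Lemma \ref{lem:flux}. Then \eqref{eq:doob} gives \eqref{eq:loc} with
\[
W\lesssim\big(d^{2/3}+\sqrt{d/\sigma}\big)\log d.
\]
Proposition \ref{prop:loc} completes the proof of Theorem \ref{thm:small}. \qed

\end{document}
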